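\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand*{\R}{\mathbf{R}}
\newcommand*{\C}{\mathbf{C}}
\newcommand*{\HH}{\mathbf{H}}
\newcommand*{\K}{\mathbf{K}}
\newcommand*{\fp}{\mathfrak{p}}
\newcommand*{\fa}{\mathfrak{a}}
\newcommand*{\fk}{\mathfrak{k}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\title[Quasi-isometries in infinite dimension]{Infinite dimensional symmetric spaces and their quasi-isometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
B.~Kleiner and B.~Leeb proved in \cite{KL} that every quasi-isometry of an irreducible symmetric space of non-compact type and rank at least two lies at bounded distance from an isometry. We decide what remains of this theorem in infinite dimension: it holds if and only if the rank is finite. For Gromov's spaces $\mathrm{O}(p,\infty)/\mathrm{O}(p)\times\mathrm{O}(\infty)$, $p\geq2$, and their complex and quaternionic analogues we prove rigidity and obtain the classification up to quasi-isometry. Our bound does not depend on the dimension, so that the constant of Kleiner and Leeb depends on the space only through its rank. A space of infinite rank, on the contrary, is $(1+\varepsilon)$-bi-Lipschitz equivalent to its product with a Hilbert space for every $\varepsilon>0$.
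\end{abstract}
\maketitle

\section{Preliminaries}

A map $f:X\to Y$ between metric spaces is an $(L,A)$-quasi-isometry if
\[
L^{-1}d(x,x')-A\leq d(f(x),f(x'))\leq L\,d(x,x')+A
\]
for all $x,x'\in X$, and if every point of $Y$ is within $A$ of a point of $f(X)$. We say that $X$ is \emph{rigid} if each of its self quasi-isometries lies at bounded distance from an isometry. A bijection is $L$-bi-Lipschitz if it and its inverse are $L$-Lipschitz. We write $B(x,r)$ for a closed ball and $N_r(Z)$ for the union of the balls $B(z,r)$, $z\in Z$. The rank of a $\mathrm{CAT}(0)$ space is the supremum of the dimensions of the Euclidean spaces that embed isometrically in it. We refer to \cite{BH} for $\mathrm{CAT}(0)$ spaces, and to \cite{KL} for ultralimits and buildings. A non-principal ultrafilter $\omega$ on the integers is fixed throughout.

Margulis conjectured that the finite dimensional irreducible symmetric spaces of non-compact type and rank at least two are rigid. This was proved in \cite{KL}, and again by a different method in \cite{EF}. In \cite[\S6]{Gr} Gromov proposed to study the infinite dimensional analogues of these spaces and their rigidity. Let us describe them.

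Let $\mathcal{S}$ be the space of symmetric Hilbert--Schmidt operators on a separable real Hilbert space. We write $\|\cdot\|$ for the Hilbert--Schmidt norm and $\|\cdot\|_\infty$ for the operator norm. The set $\exp(\mathcal{S})$ is a Riemannian symmetric space of non-positive curvature, a tangent vector $U$ at $a$ having length $\|a^{-1/2}Ua^{-1/2}\|$, and $\exp$ is a diffeomorphism onto it. A Lie triple system is a closed subspace $\fp\subset\mathcal{S}$ such that $[[\fp,\fp],\fp]\subset\fp$. The set $\exp(\fp)$ is then a totally geodesic symmetric subspace, whose rank is the supremum of the dimensions of the abelian subspaces of $\fp$ (see \cite{dlH} and \cite[\S2]{D1}).

\begin{defi}
Let $\K$ be $\R$, $\C$ or $\HH$, let $p\geq1$ be an integer and let $\kappa\geq p$ be a cardinal, finite or not. On the right $\K$-space $V=\K^p\oplus\ell^2(\kappa,\K)$ let $\beta$ be the Hermitian form, linear in the second variable, which is the scalar product of the first summand minus that of the second. We write $X_p(\K,\kappa)$ for the set of $p$-dimensional subspaces of $V$ on which $\beta$ is positive definite.
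\end{defi}

A point $x$ of this set determines a scalar product on $V$, by changing the sign of $\beta$ on $x^\perp$. Every point can be written uniquely $e^Sx$, where $S$ is an operator of finite rank which is skew for $\beta$ and self-adjoint for this scalar product. We normalise the metric by $d(x,e^Sx)=\|S\|$, where $\|M\|^2=\operatorname{Re}\Tr(M^*M)$.

The following classification is due to Duchesne \cite{D2}.

\begin{prop}\label{prop:classif}
Let $X$ be an irreducible, separable, simply connected Riemannian symmetric space of infinite dimension with non-positive curvature operator. Up to scaling, $X$ is either one of the $X_p(\K,\aleph_0)$ or one of ten classical spaces of infinite rank, each of which has the form $\exp(\fp)$.
\end{prop}

The geometry of $X=X_p(\K,\kappa)$ is described in \cite[\S2]{D1} (see also \cite{D3} for arbitrary $\kappa$). It is a complete $\mathrm{CAT}(0)$ space in which geodesics extend uniquely. If $W\subset V$ is a finite dimensional subspace containing a point of $X$, then the set $X(W)$ of points contained in $W$ is a totally geodesic copy of $X_p(\K,\dim W-p)$. Every finite subset of $X$, and so every Euclidean subspace, lies in such an $X(W)$. In particular $X$ has rank $p$. We reserve the word \emph{flat} for isometric copies of $\R^p$. By the finite dimensional theory, every geodesic lies in a flat and every flat lies in some $X(W)$ with $\dim W=2p$.

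\begin{defi}
The space $X_p(\K,\kappa)$ is \emph{large} if $\kappa\geq\max(3p,13000)$. A \emph{slice} of a large space is a subspace $X(W)$ with $\dim W=4p$.
\end{defi}

For each $p$ only finitely many spaces fail to be large, and they are finite dimensional. The number $13000$ only serves in Lemma \ref{lem:types}. Any three points of a large space lie in a common slice, and so do any two flats. The Tits boundary $\partial X$ is therefore the union of those of the slices. It is the thick spherical building of type $B_p$ whose vertices are the non-zero totally isotropic subspaces of $V$.

Duchesne proved in \cite{D1} that the asymptotic cones of $X_p(\K,\aleph_0)$ are Euclidean buildings, and determined the isometries when $\K=\R$. To our knowledge, rigidity had not been decided for any infinite dimensional space of higher rank. We settle the finite rank in Theorem \ref{thm:finite} and the infinite rank in Theorem \ref{thm:infinite}. For the former we follow the plan of \cite{KL}, which in turn builds on \cite{Mo}: asymptotic cones, then flats, then the building at infinity. We need the following results, proved in \cite[\S\S4.6, 5.2 and 6.4]{KL}.

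\begin{prop}\label{prop:KL}
\begin{enumerate}
\item An asymptotic cone of a finite dimensional symmetric space of non-compact type, of rank $p$ and Weyl group $\mathcal{W}$, is a thick Euclidean building modelled on $(\R^p,\R^p\rtimes\mathcal{W})$. The types of its segments and its charts are the ultralimits of those of the symmetric space.
\item In a Euclidean building of rank $p$, every isometric copy of $\R^p$ is an apartment.
\item Consider an irreducible thick Euclidean building of rank at least two whose affine Weyl group contains all the translations. Every homeomorphism from it onto a Euclidean building is a homothety.
\end{enumerate}
\end{prop}

We also need the uniqueness of the projective embedding of a polar space in characteristic different from two, due to Tits \cite[Theorem 8.6]{Ti}. That theorem allows infinite dimensional vector spaces, and its exceptions occur only when $\dim V=4$. We use it in the following form.

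\begin{prop}\label{prop:Tits}
Let $(V,\beta)$ and $(V',\beta')$ define large spaces of the same rank $p\geq2$, over $\K$ and $\K'$. Every bijection between their sets of isotropic lines that preserves orthogonality in both directions is induced by a bijection $T:V\to V'$ which is semilinear for some ring isomorphism $\tau:\K\to\K'$.
\end{prop}

\section{More on asymptotic cones and flats}

In order to get uniform bounds we must let the space vary when we form an asymptotic cone. For a constant sequence of separable spaces, the building structure below is that of \cite[Theorem 1.2]{D1}.

\begin{prop}\label{prop:cone}
Let $X_n$ be large spaces of rank $p$, let $x_n\in X_n$ and let $s_n\to\infty$. The ultralimit $X_\omega$ of $(X_n,d/s_n,x_n)$ is a thick Euclidean building modelled on $(\R^p,\R^p\rtimes\mathcal{W})$, where $\mathcal{W}$ is the group of signed permutations. Its apartments are the non-empty ultralimits of flats.
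\end{prop}
\begin{proof}
We may assume that $\K$ does not depend on $n$. The space $X_\omega$ is a complete $\mathrm{CAT}(0)$ space. The distance on $X_n$ with values in the Weyl chamber is $1$-Lipschitz in each variable, because this statement involves only three points. It therefore passes to the limit and assigns a type to every segment of $X_\omega$. We take as charts the ultralimits of the rescaled type-preserving parametrisations of flats.

Each of the four axioms of a Euclidean building in \cite[\S4.1]{KL} concerns three points, or one segment, ray or line, or two charts. Segments, rays and lines of $X_\omega$ are ultralimits of segments \cite[\S2.4]{KL}. In every case, then, the objects concerned lie in an ultralimit $Z_\omega$ of slices $Z_n\subset X_n$. This is a convex subset of $X_\omega$ and an asymptotic cone of the fixed space $X_p(\K,3p)$, whose Weyl group is $\mathcal{W}$. By Proposition \ref{prop:KL}(1) the axiom holds in $Z_\omega$, for the same types and charts, and so it holds in $X_\omega$. Every wall also lies in some $Z_\omega$, whence thickness.
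\end{proof}

Since our spaces are not locally compact, a sequence of flats meeting a given ball need not have a convergent subsequence. The next estimate will take the place of compactness.

\begin{lemma}\label{lem:exp}
There is a constant $C=C(p)$ with the following property. Let $E$ and $E'$ be flats in a large space of rank $p$, let $z\in E$ and let $s>0$. If $E\cap B(z,s)\subset N_{s/16}(E')$, then $d(z,E')\leq Ce^{-s/4}$.
\end{lemma}
\begin{proof}
We work in a slice $X(W)$ containing both flats. Adjoints and norms refer to the scalar product determined by $z$. Let $\fk\oplus\fp$ be the Cartan decomposition at $z$ of the Lie algebra of the unitary group of $(W,\beta)$, and write $E=\exp(\fa)z$ with $\fa\subset\fp$ maximal abelian. An element $a\in\fa$ has eigenvalues $0,\pm a_1,\ldots,\pm a_p$, and $\|a\|^2=2\sum a_i^2$. The roots are among the forms $\pm a_i$, $\pm2a_i$ and $\pm a_i\pm a_j$.

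Let $e^Sz$, with $S\in\fp$, be the point of $E'$ nearest to $z$. Then $E'=e^S\exp(\fa')z$, where $\fa'\subset\fp$ is maximal abelian and orthogonal to $S$. Choose $H\in\fa'$ with eigenvalues $0,\pm1,\ldots,\pm p$. The operator $\ad H$ is self-adjoint with integer eigenvalues. Its kernel is contained in $\fa'\oplus\fk$ and so is orthogonal to $S$. Hence
\begin{equation}\label{eq:reg}
\|[S,H]\|\geq\|S\|.
\end{equation}

We first show that $M=e^SHe^{-S}$ is almost normal. Let $a\in\fa$ with $\|a\|\leq s$. By hypothesis $e^a=e^Se^be^Tk$, where $b\in\fa'$, $T\in\fp$, $\|T\|\leq s/16$ and $k$ fixes $z$. As $b$ commutes with $H$ and $k$ is unitary,
\[
\|e^{-a}Me^a\|=\|e^{-T}He^T\|\leq e^{s/8}\|H\|.
\]
Let $M=M_0+\sum_\alpha M_\alpha$ be the root decomposition with respect to $\fa$. It is orthogonal, so the left hand side is at least $\|M_0\|$ and at least $e^{-\alpha(a)}\|M_\alpha\|$. For each root $\alpha$ we can choose $a$ with $\alpha(a)\leq-s/2$. Therefore
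\[
\|M_0\|\leq e^{s/8}\|H\|,\qquad \|M_\alpha\|\leq e^{-3s/8}\|H\|.
\]
Now $M_0$ is the sum of an element of $\fa$ and of an element of $\fk$ commuting with $\fa$, so that $[M_0,M_0^*]=0$. Expanding the commutator we obtain $\|[M,M^*]\|\leq Ce^{-s/4}$, where $C$ depends only on $p$.

Finally put $D=\ad S$. This operator is self-adjoint, it exchanges $\fk$ and $\fp$, and $M=e^DH$. Hence
\begin{align*}
\langle[M,M^*],S\rangle&=\langle M,DM\rangle=\langle H,De^{2D}H\rangle\\
&=\langle H,D\sinh(2D)H\rangle\geq2\|DH\|^2\geq2\|S\|^2,
\end{align*}
by \eqref{eq:reg}. It follows that $d(z,E')=\|S\|\leq\|[M,M^*]\|\leq Ce^{-s/4}$.
\end{proof}

\section{Images of flats}

In this section $p\geq2$, and the constants $L$ and $A$ are fixed.

\begin{prop}\label{prop:homothety}
Let $f_n:X_n\to Y_n$ be $(L,A)$-quasi-isometries from large spaces of rank $p$ to large spaces of rank $p'$. Let $x_n\in X_n$ and $s_n\to\infty$. Form the rescaled ultralimits $X_\omega$ and $Y_\omega$ with base points $x_n$ and $f_n(x_n)$. Then the induced map $f_\omega:X_\omega\to Y_\omega$ is a surjective homothety. In particular $p'=p$.
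\end{prop}
\begin{proof}
The map $f_\omega$ is an $L$-bi-Lipschitz bijection. The group of signed permutations is irreducible, so Propositions \ref{prop:cone} and \ref{prop:KL}(3) apply.
\end{proof}

\begin{lemma}\label{lem:approx}
For every $\varepsilon>0$ there is $s_0=s_0(p,L,A,\varepsilon)$ with the following property. Let $f:X\to Y$ be an $(L,A)$-quasi-isometry between large spaces of rank $p$, and let $Q$ be the image of a flat. For all $y\in Q$ and $s\geq s_0$ there is a flat $E\subset Y$ such that
\[
Q\cap B(y,s)\subset N_{\varepsilon s}(E)\quad\text{and}\quad E\cap B(y,s)\subset N_{\varepsilon s}(Q).
\]
\end{lemma}
\begin{proof}
Otherwise there are counterexamples $f_n$, $Q_n=f_n(F_n)$, $y_n=f_n(x_n)$ with $x_n\in F_n$, and $s_n\to\infty$. The ultralimit of the sets $Q_n$ is $f_\omega(F_\omega)$, which is isometric to $\R^p$ by Proposition \ref{prop:homothety}. It is thus an apartment, that is, the ultralimit of some flats $E_n\subset Y_n$. One of the two inclusions fails for $E_n$, for $\omega$-almost every $n$. In the limit we get a point of one of these two equal sets at distance at least $\varepsilon$ from the other, which is absurd.
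\end{proof}

\begin{prop}\label{prop:flats}
There is $D_0=D_0(p,L,A)$ such that, for every $(L,A)$-quasi-isometry $f:X\to Y$ between large spaces of rank $p$ and every flat $F\subset X$, there is a flat $F'\subset Y$ with $f(F)\subset N_{D_0}(F')$.
\end{prop}
\begin{proof}
Take $\varepsilon=1/2000$ and let $s_0$ be given by Lemma \ref{lem:approx}. Put $s_k=2^ks_0$ and $\eta_k=Ce^{-s_k/16}$. After increasing $s_0$ we may assume that $\varepsilon s_0\geq1$ and $\sum_k\eta_k\leq1$. We set $D_0=\varepsilon s_0+1$.

Let $Q=f(F)$, fix $y\in Q$, and let $E_k$ be the flat given by Lemma \ref{lem:approx} at the scale $s_k$. Passing through $Q$ we see that, inside $B(y,s_k/2)$, each of $E_k$ and $E_{k+1}$ lies within $3\varepsilon s_k$ of the other. By Lemma \ref{lem:exp} with $s=s_k/4$, inside $B(y,s_k/4)$ each of them lies within $\eta_k$ of the other. Projecting from one flat to the next, upwards or downwards, we deduce that for $i,j\geq k$
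\begin{equation}\label{eq:cauchy}
z\in E_i\cap B(y,s_k/8)\quad\Longrightarrow\quad d(z,E_j)\leq\sum_{l\geq k}\eta_l\leq1.
\end{equation}
Indeed the successive projections never leave $B(y,s_k/8+1)\subset B(y,s_k/4)$.

Two things follow. First $d(y,E_j)\leq D_0$ for all $j$. Secondly, for every $R$ the set $B(y,R)\cap\bigcup_jE_j$ is totally bounded. Indeed, when $s_k\geq8R$ it lies within $\sum_{l\geq k}\eta_l$ of a bounded part of $E_0\cup\cdots\cup E_k$. Choose isometric parametrisations $\iota_j:\R^p\to E_j$ with $d(y,\iota_j(0))\leq D_0$. As $Y$ is complete, Ascoli's theorem gives a subsequence converging uniformly on bounded sets. The image of the limit is a flat $E(y)$, and $d(y,E(y))\leq D_0$. By \eqref{eq:cauchy} and the choice of $E_k$ we have, for every $k$,
\begin{equation}\label{eq:limit}
\begin{aligned}
E(y)\cap B(y,s_k/9)&\subset N_{3\varepsilon s_k}(Q),\\
Q\cap B(y,s_k/9)&\subset N_{3\varepsilon s_k}(E(y)).
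\end{aligned}
\end{equation}

It remains to see that $E(y)$ does not depend on $y$. Let $y'\in Q$ and $z\in E(y)$. For large $k$, the first inclusion of \eqref{eq:limit} shows that every point of $E(y)\cap B(z,s_k/10)$ is within $3\varepsilon s_k$ of a point of $Q\cap B(y',s_k/9)$. By the second inclusion, applied to $y'$, it is within $6\varepsilon s_k\leq s_k/160$ of $E(y')$. Lemma \ref{lem:exp} gives $d(z,E(y'))\leq Ce^{-s_k/40}$, and so $z\in E(y')$. By symmetry $E(y)=E(y')$, and we take this flat for $F'$.
\end{proof}

\begin{prop}\label{prop:boundary}
In the same situation there is an isometry $\varphi$ of $\partial X$ onto $\partial Y$ such that $\varphi(\partial F)=\partial F'$ for every flat $F$. It is a simplicial isomorphism.
\end{prop}
\begin{proof}
Fix $x\in X$ and apply Proposition \ref{prop:homothety} to the constant sequences $f$ and $x$, with $s_n=n$. A point $\xi\in\partial X$ defines a ray $\rho_\xi$ issuing from the base point of $X_\omega$, and
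\[
d(\rho_\xi(1),\rho_\zeta(1))=2\sin\bigl(\angle(\xi,\zeta)/2\bigr)
\]
by \cite[Proposition II.9.8]{BH}. The ultralimit $F_\omega$ of a constant sequence of flats is the union of the $\rho_\xi$, $\xi\in\partial F$. The same holds in $Y$.

By Proposition \ref{prop:flats} the homothety $f_\omega$ maps $F_\omega$ into $F'_\omega$, and hence onto it. So it maps each $\rho_\xi$ onto a ray $\rho_{\varphi(\xi)}$. The map $\varphi$ preserves angles and satisfies $\varphi(\partial F)=\partial F'$. It is surjective because the argument also applies to a quasi-inverse of $f$, which induces $f_\omega^{-1}$.

In a thick spherical building of dimension $p-1$, the interior points of chambers are exactly the points having a neighbourhood homeomorphic to $\R^{p-1}$, and the simplices are the intersections of chambers. Hence $\varphi$ is simplicial.
\end{proof}

\section{Case of finite rank}

We keep the notation of Proposition \ref{prop:boundary}. Write $X=X_p(\K,\kappa)$ and $Y=X_p(\K',\kappa')$, with underlying forms $(V,\beta)$ and $(V',\beta')$.

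\begin{lemma}\label{lem:types}
The map $\varphi$ preserves the dimension of totally isotropic subspaces.
\end{lemma}
\begin{proof}
A simplicial isomorphism of buildings induces an isomorphism of their Coxeter diagrams. The diagram $B_p$ has no symmetry for $p\geq3$. So let $p=2$, where we must exclude that $\varphi$ exchanges isotropic lines and isotropic planes.

Call two vertices of the same type \emph{related} if they are equal or have a common neighbour. Two lines are related when they are orthogonal, and two planes when their intersection is non-zero. Given vertices $v_1,\ldots,v_n$ of one type, let $\mathcal{N}_j$ be the set of vertices related to each of $v_1,\ldots,v_j$. We define the \emph{length} of the type as the supremum of the $n$ for which one can have $v_1$ and $v_2$ unrelated and
\[
\mathcal{N}_2\supsetneq\mathcal{N}_3\supsetneq\cdots\supsetneq\mathcal{N}_n.
\]
This number is preserved by simplicial isomorphisms.

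Consider first planes. Every element of $\mathcal{N}_2$ lies in $W=v_1\oplus v_2$, which has real dimension $4d$ with $d\leq4$. For a real subspace $u$ of $W$ let $[u]$ be a generator of its top exterior power, with $[0]=1$. A plane $u\subset W$ is related to $v_j$ if and only if $[u]\wedge[v_j\cap W]=0$. The sets $\mathcal{N}_j$ are thus cut out of $\mathcal{N}_2$ by a decreasing sequence of linear subspaces of $\bigwedge_\R^{2d}W$. So the length is at most $2+\binom{16}{8}=12872$.

Consider now lines. Take pairwise orthogonal vectors $h,h',w_0,\ldots,w_m$ with $m=12999$, the first two of square $1$ and the others of square $-1$. Let $v_1$ and $v_2$ be spanned by $h+w_0$ and $h-w_0$, and let $v_{j+2}$ be spanned by $h+w_j$ for $j\geq1$. The line spanned by $h'+w_j$ lies in $\mathcal{N}_{j+1}$ but not in $\mathcal{N}_{j+2}$. So the length exceeds $13000$, and the two types cannot be exchanged.
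\end{proof}

We have not shown that $\varphi$ is continuous for the cone topology. The next Lemma shows that this is not needed.

\begin{lemma}\label{lem:similitude}
We have $\K=\K'$ and $\kappa=\kappa'$, and $\varphi$ is induced by an isometry $g$ of $X$ onto $Y$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:types}, $\varphi$ gives a bijection of isotropic lines preserving orthogonality in both directions. Let $T$ and $\tau$ be given by Proposition \ref{prop:Tits}.

Let $u\neq0$ be isotropic. Since $p\geq2$, the hyperplanes $u^\perp$ and $(Tu)^\perp$ are spanned by their isotropic vectors, and so $T(u^\perp)=(Tu)^\perp$. There is thus a scalar $c(u)\neq0$ such that
\[
\beta'(Tu,Tv)=c(u)\,\tau(\beta(u,v))\qquad\text{for all }v\in V.
\]
If $u$ and $w$ are isotropic, orthogonal and linearly independent, then $u+w$ is isotropic, and additivity in the first variable gives $c(u)=c(u+w)=c(w)$. Any two non-zero isotropic vectors are joined by at most two such steps, so $c$ is constant. The formula then holds for all $u\in V$, because every vector is a sum of isotropic ones.

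Take $u=v$ with $\beta(u,u)=1$. We find that $c$ is real, and on replacing $u$ by $u\lambda$ that $\overline{\tau(\lambda)}=\tau(\bar\lambda)$. Hence $\tau$ restricts to an automorphism of $\R$, which must be the identity. So $T$ is $\R$-linear and $\K=\K'$. Moreover $c>0$, since $V'$ has no positive subspace of dimension greater than $p$. After rescaling $T$ we have $c=1$.

Then $T$ induces a bijection $g:X\to Y$, and carries the norm determined by $x$ to the norm determined by $g(x)$. Consequently $\kappa=\kappa'$. Since $g(e^Sx)=e^{TST^{-1}}g(x)$ and $\|TST^{-1}\|=\|S\|$, the map $g$ is an isometry. Its boundary map agrees with $\varphi$ on isotropic lines, hence on all vertices, hence everywhere.
\end{proof}

\begin{thm}\label{thm:finite}
For $p\geq2$, $L\geq1$ and $A\geq0$ there is a constant $D=D(p,L,A)$ with the following property. Let
\[
f:X_p(\K,\kappa)\to X_{p'}(\K',\kappa')
\]
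be an $(L,A)$-quasi-isometry between large spaces, for instance between infinite dimensional ones. Then $p=p'$, $\K=\K'$ and $\kappa=\kappa'$, and there is a surjective isometry $g$ such that $d(f(x),g(x))\leq D$ for all $x$. No other isometry lies at bounded distance from $f$.
\end{thm}
\begin{proof}
The equalities come from Proposition \ref{prop:homothety} and Lemma \ref{lem:similitude}. Let $g$ be the isometry given by that Lemma. For every flat $F$, the flats $F'$ and $g(F)$ have the same boundary. They lie in a common slice, so they are equal. Thus $f(F)\subset N_{D_0}(g(F))$.

Let $x$ be a point. Choose two orthogonal $p$-dimensional subspaces $W_1$ and $W_2$ of $x^\perp$, and flats $F_i\subset X(x\oplus W_i)$ through $x$. Their tangent spaces at $x$ are orthogonal. There are points $y_i\in g(F_i)$ within $D_0$ of $f(x)$. By the $\mathrm{CAT}(0)$ inequality for a right angle,
\[
d(g(x),y_1)\leq d(y_1,y_2)\leq2D_0.
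\]
Hence $d(f(x),g(x))\leq3D_0$.

An isometry at bounded distance from $g$ maps each $F_i$ onto a flat with the same boundary as $g(F_i)$, that is, onto $g(F_i)$. Since $F_1\cap F_2=\{x\}$, it agrees with $g$ at $x$.
\end{proof}

\begin{rmk}
In particular the group of quasi-isometries of a large space of rank at least two, taken modulo bounded distance, is its isometry group. By uniqueness of $g$, every quasi-action of a group on such a space is uniformly close to an isometric action.
\end{rmk}

The Theorem also says something about finite dimensional spaces, for which the bound of \cite{KL} depends on the space.

\begin{cor}\label{cor:rank}
For $p\geq2$, $L\geq1$ and $A\geq0$ there is $D'(p,L,A)$ with the following property. Let $X$ be a finite dimensional irreducible symmetric space of non-compact type and rank $p$, scaled so that its least sectional curvature is $-1$. Then every $(L,A)$-quasi-isometry of $X$ is within $D'(p,L,A)$ of an isometry.
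\end{cor}
\begin{proof}
By Cartan's classification, all but finitely many of these spaces are rescalings of large spaces $X_p(\K,\kappa)$. The scaling factor does not depend on $\kappa$, because every tangent plane is tangent to a slice. So Theorem \ref{thm:finite} applies to them, and \cite{KL} applies to the remaining ones.
\end{proof}

\section{Case of infinite rank}

Let now $X=\exp(\fp)$ for a Lie triple system $\fp\subset\mathcal{S}$. We identify $X$ with $\fp$ through the exponential. The differential of $\exp$ at $S$ sends $H$ to $\int_0^1e^{tS}He^{(1-t)S}\,dt$. So in these coordinates a tangent vector $H$ at $S$ has length $\|J(S)H\|$, where
\[
J(S)=\int_{-1/2}^{1/2}e^{t\ad S}\,dt.
\]
This is a self-adjoint operator on the space of Hilbert--Schmidt operators, and $J(S)\geq1$. We write the square of the length as $\|H\|^2+q_S(H)$, where
\[
q_S(H)=\langle(J(S)^2-1)H,H\rangle\geq0.
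\]

\begin{defi}
A subspace $W\subset\mathcal{S}$ is \emph{$\delta$-diffuse} if $\|H\|_\infty\leq\delta\|H\|$ for all $H\in W$.
\end{defi}

On a ball of given radius, the term $q$ hardly sees diffuse directions.

\begin{lemma}\label{lem:diffuse}
Assume that $\|S\|,\|S'\|\leq R$ and $\|H\|,\|H'\|\leq m$, and that $S'-S$ and $H'-H$ lie in a $\delta$-diffuse subspace. Then
\[
|q_{S'}(H')-q_S(H)|\leq12\,\delta Re^{2R}m^2.
\]
\end{lemma}
\begin{proof}
As an operator on Hilbert--Schmidt operators, $\ad S$ has norm at most $2\|S\|_\infty\leq2R$. From the integral formula we get
\[
\|J(S)\|_\infty\leq e^R,\qquad\|J(S')-J(S)\|_\infty\leq e^R\|S'-S\|_\infty\leq2\delta Re^R.
\]
It follows that $|q_{S'}(H')-q_S(H')|\leq4\delta Re^{2R}m^2$.

Put $U=H'-H$. This time we estimate the commutator by $\|[S,U]\|\leq2\|S\|\,\|U\|_\infty$. Since $\|e^{t\ad S}U-U\|\leq|t|e^R\|[S,U]\|$ for $|t|\leq1/2$, we obtain
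\[
\|(J(S)-1)U\|\leq Re^R\|U\|_\infty\leq2\delta Re^Rm.
\]
Therefore
\[
|q_S(H')-q_S(H)|=|\langle(J(S)+1)(J(S)-1)U,H'+H\rangle|\leq8\delta Re^{2R}m^2.
\]
The Lemma follows by adding the two estimates.
\end{proof}

\begin{lemma}\label{lem:subspaces}
Assume that $X$ has infinite rank, and let $(\delta_k)_{k\geq1}$ be a decreasing sequence of positive numbers. There are pairwise orthogonal closed subspaces $V_1,V_2,\ldots$ of $\fp$, all of infinite dimension, such that the Hilbert sum $W_k=\bigoplus_{i\geq k}V_i$ is $\delta_k$-diffuse for every $k$.
\end{lemma}
\begin{proof}
We use an observation usually attributed to V.~Milman. An abelian subspace $\fa\subset\fp$ of dimension $n$ can be diagonalised simultaneously. Let $H$ be an extreme point of its unit ball for $\|\cdot\|_\infty$. Then at least $n$ diagonal entries of $H$ have modulus one. Otherwise some non-zero element of $\fa$ would vanish at all those entries, and as the entries of $H$ tend to zero we could add and subtract a small multiple of it without leaving the ball. Hence $\|H\|_\infty\leq\|H\|/\sqrt n$.

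Every subspace of finite codimension in $\fp$ contains abelian subspaces of arbitrarily large dimension. So we can choose one after the other the vectors of an orthonormal family $(H_{k,j})_{k,j\geq1}$ in $\fp$ with $\|H_{k,j}\|_\infty\leq2^{-k-j}\delta_k$. We let $V_k$ be the closed span of the $H_{k,j}$, $j\geq1$.
\end{proof}

We shall make room for an extra Hilbert factor by shifting the spaces $V_k$, leaving more and more of them alone as we move away from the origin. Turning slowly from one linear isometry to another, sphere by sphere, is a classical device. It appears in the logarithmic spiral of John \cite{Jo}, and in the uniform homeomorphisms between Banach spaces that originate with Ribe \cite{Ri}.

\begin{thm}\label{thm:infinite}
Let $X=\exp(\fp)$ have infinite rank. For every $\varepsilon>0$ there is a $(1+\varepsilon)$-bi-Lipschitz diffeomorphism from the Riemannian product $X\times\ell^2$ onto $X$.
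\end{thm}
\begin{proof}
Fix $0<\eta<1/100$ and put $r_k=e^{k/\eta}$. Apply Lemma \ref{lem:subspaces} to the numbers $\delta_k$ defined by
\[
12\,\delta_k\,r_{k+1}e^{2r_{k+1}}=\eta.
\]
Identify each $V_k$ isometrically with $V_0=\ell^2$, and let $\pr:\fp\oplus V_0\to\fp$ be the projection.

For $k\geq1$ let $U_k:\fp\oplus V_0\to\fp$ be the surjective linear isometry which is the identity on the orthogonal complement of $W_k$ in $\fp$, which sends $V_0$ to $V_k$, and which sends $V_i$ to $V_{i+1}$ for $i\geq k$. Then $U_{k+1}=\sigma_kU_k$, where $\sigma_k$ exchanges $V_k$ and $V_{k+1}$. The $(-1)$-eigenspace of $\sigma_k$ has infinite dimension, so it carries an orthogonal complex structure $A_k$. We extend $A_k$ by zero to a skew operator of norm one on $\fp$. Its range lies in $W_k$, and $\sigma_k=e^{\pi A_k}$.

Let $\theta:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$, with $|\theta'|\leq2$. We put $U(r)=U_1$ for $r\leq r_1$, and
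\[
U(r)=e^{\pi\theta(\eta\log r-k)A_k}\,U_k\qquad\text{for }r_k\leq r\leq r_{k+1}.
\]
This is a smooth path of surjective linear isometries, and $\|U'(r)\|_\infty\leq2\pi\eta/r$. The map
\[
\Psi:\fp\oplus V_0\to\fp,\qquad\Psi(Z)=U(\|Z\|)Z,
\]
preserves the norm. It is a diffeomorphism, with inverse $S\mapsto U(\|S\|)^{-1}S$.

Let $Y$ be a tangent vector at $Z$. Put
\[
S=\pr Z,\qquad H=\pr Y,\qquad S'=\Psi(Z),\qquad H'=d\Psi_Z(Y).
\]
The squared length of $Y$ in $X\times\ell^2$ is $\|Y\|^2+q_S(H)$, and that of its image in $X$ is $\|H'\|^2+q_{S'}(H')$. We compare these two sums term by term.

With $r=\|Z\|$ we have $H'=U(r)Y+\rho\,U'(r)Z$, where $|\rho|\leq\|Y\|$. Hence $\|H'\|$ and $\|Y\|$ differ by at most $2\pi\eta\|Y\|$. In particular $\|H'\|\leq2\|Y\|$ and
\[
\bigl|\,\|H'\|^2-\|Y\|^2\bigr|\leq19\eta\|Y\|^2.
\]

Let $k\geq1$ be the least integer with $r\leq r_{k+1}$. Both $U(r)-\pr$ and $U'(r)$ take their values in $W_k$. So $S'-S$ and $H'-H$ lie in this $\delta_k$-diffuse subspace. Lemma \ref{lem:diffuse}, with $R=r_{k+1}$ and $m=2\|Y\|$, gives
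\[
|q_{S'}(H')-q_S(H)|\leq4\eta\|Y\|^2.
\]

Since $q_S(H)\geq0$, the map $\Psi$ multiplies the squared length of every tangent vector by a factor between $1-23\eta$ and $1+23\eta$. It is therefore $(1+\varepsilon)$-bi-Lipschitz when $\eta$ is small enough.
\end{proof}

\begin{cor}
Let $X$ be an irreducible, separable, simply connected Riemannian symmetric space with non-positive curvature operator and of rank at least two. Then $X$ is rigid if and only if its rank is finite. If the rank is infinite then, for every $L>1$, some $L$-bi-Lipschitz diffeomorphism of $X$ lies at infinite distance from every isometry.
\end{cor}
\begin{proof}
In finite dimension this is \cite{KL}. In infinite dimension we use Proposition \ref{prop:classif}. If the rank is finite, Theorem \ref{thm:finite} applies.

If it is infinite, choose $\varepsilon>0$ with $(1+\varepsilon)^5\leq L$, and let $\Psi$ be given by Theorem \ref{thm:infinite}. Let $h(x,t)=(x,(1+\varepsilon)^3t)$ on $X\times\ell^2$. Then $\Psi h\Psi^{-1}$ is $L$-bi-Lipschitz. It multiplies the distance between $\Psi(x,0)$ and $\Psi(x,t)$ by at least $1+\varepsilon$. This distance is unbounded as $t$ varies, whereas a map at bounded distance from an isometry changes distances by a bounded amount.
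\end{proof}

\begin{rmk}
In finite dimension the dimension of the Euclidean de Rham factor is a quasi-isometry invariant of symmetric spaces of non-positive curvature \cite{KL}. By Theorem \ref{thm:infinite}, in infinite rank neither this dimension nor irreducibility is preserved, even by maps of distortion arbitrarily close to one.
\end{rmk}

Lemma \ref{lem:diffuse} also shows that the dependence on the rank in Corollary \ref{cor:rank} cannot be removed. Let $P_n=\mathrm{SL}_n(\R)/\mathrm{SO}(n)$, realised as the exponential of the traceless symmetric matrices. With the metric of this section its least sectional curvature does not depend on $n$.

\begin{prop}
For every $L>1$ there is $c>0$ such that, for all large $n$, some $L$-bi-Lipschitz diffeomorphism of $P_n$ lies at distance at least $c\log n$ from every isometry.
\end{prop}
\begin{proof}
Fix $0<\eta<1/100$ and put $R=\frac15\log n$. There is a traceless diagonal matrix $H_0$ with $\|H_0\|=1$ and $\|H_0\|_\infty\leq\delta=(n-1)^{-1/2}$. For large $n$ we have $12\delta Re^{2R}\leq\eta$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ near $0$ and to $0$ beyond $1/2$, with $|\chi'|\leq3$. Put
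\[
\Psi(S)=S+\eta R\,\chi(\|S\|/R)H_0.
\]
The differential of $\Psi$ is within $3\eta$ of the identity, so $\Psi$ is a diffeomorphism. It is the identity for $\|S\|\geq R/2$, and elsewhere $\|\Psi(S)\|\leq R$. As in the proof of Theorem \ref{thm:infinite}, Lemma \ref{lem:diffuse} shows that $\Psi$ multiplies squared lengths by a factor between $1-13\eta$ and $1+13\eta$. So it is $L$-bi-Lipschitz if $\eta$ is small enough in terms of $L$.

The only isometry at finite distance from $\Psi$ is the identity, and $\Psi$ moves the origin by $\eta R$. We may thus take $c=\eta/5$.
\end{proof}

\begin{question}
Theorem \ref{thm:finite} classifies the irreducible infinite dimensional spaces of finite rank at least two up to quasi-isometry. Are the ten classical spaces of infinite rank pairwise distinct up to quasi-isometry? In finite dimension, is $\log n$ the true order of the best constant in the rigidity theorem for $P_n$, when $L>1$ and $A$ are fixed?
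\end{question}

\end{document}
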